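\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}[1]{\langle #1 \rangle}

\begin{document}

\title{Wave turbulence for the Benjamin-Bona-Mahony equation: oscillations, damping and revivals for the correlations between the solution and its initial datum}
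\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the BBM equation with a nonlinearity of size $\eps$ on a torus of size $L$, and the correlation between the solution at time $t\eps^{-2}$ and its Gaussian initial datum. For the invariant measure we compute this correlation under every scaling law. It oscillates if $L\ll\eps^{-2}$, it is exponentially damped if $L\gg\eps^{-2}$, and it has periodic revivals if $L\sim\eps^{-2}$. For general spectra we prove the oscillation law of de Suzzoni without any arithmetic condition on $L$, for $\eps$ polynomially small in $L$ and $|t|\le L^{1/2-}$.
\end{abstract}

\section{Introduction}

Wave turbulence asks how the statistics of a weakly nonlinear wave evolve when its Fourier modes start as independent Gaussian variables. This paper deals with the Benjamin-Bona-Mahony (BBM) equation
\begin{equation}\label{BBM0}
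(1-\partial_x^2)\partial_t u+\partial_x u+\eps\,\partial_x(u^2)=0,\qquad x\in L\T=\R/2\pi L\Z,
\end{equation}
and with the correlation between a Fourier mode at time $0$ and the same mode at time $t\eps^{-2}$.

Two parameters are involved. Letting $\eps\to0$ before $L\to\infty$ is the discrete regime, and the opposite order is the kinetic regime. Between them lie the scaling laws, in which $\eps$ and $L$ vary together.

The physical theory goes back to Peierls, Hasselmann and Zakharov, see the book \cite{Naz}. On the mathematical side, Lukkarinen and Spohn \cite{LS} proved the damping of equilibrium correlations for lattice Schr\"odinger equations in dimension at least $4$. Deng and Hani \cite{DH1,DH2} derived the kinetic equation for the cubic Schr\"odinger equation in dimension at least $3$. In dimension one, the derivations that we know of stop before the kinetic time, see \cite{VW} and the review \cite{GLM}. For BBM, the small amplitude limit in a fixed box was studied in \cite{dST}.

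In the discrete regime the exact resonances matter, and with them the arithmetic of the box, see \cite{FGH,DKMV,dSST,Zah}. The closest work to ours is that of de Suzzoni \cite{dS}. She showed that, in this regime, the BBM correlations rotate with an explicit frequency and keep their modulus. Her theorem assumes that $L^2$ is not a root of a quadratic polynomial with integer coefficients, which rules out all integer $L$. She expected this assumption to be unnecessary.

Here we remove the assumption, and we determine for the invariant measure what happens outside the discrete regime. The rotation law turns out to hold for $L\ll\eps^{-2}$ and to fail from this threshold on. In particular, the two limits do not commute.

\subsection{Framework and results}

Let $W=(1-\partial_x^2)^{-1}\partial_x$, whose symbol is $i\omega(\xi)$ with $\omega(\xi)=\xi/(1+\xi^2)$. Then \eqref{BBM0} reads
\begin{equation}\label{BBM}
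\partial_t u+Wu+\eps W(u^2)=0 .
\end{equation}
Let $(g_n)_{n\ge1}$ be independent standard complex Gaussian variables and $g_{-n}=\bar g_n$. The initial datum is
\[
a(x)=\sum_{n\in\Z^*}g_n\,\varphi\Big(\frac nL\Big)\frac{e^{inx/L}}{\sqrt{2\pi L}} .
\]
The function $\varphi$ is real, even, bounded and Lipschitz, and satisfies
\begin{equation}\label{hyp}
\text{either}\quad \sup_{L\ge1}\frac1L\sum_{k\in\frac1L\Z^*}\an k^2\varphi(k)^2<\infty,\qquad\text{or}\quad \varphi(\xi)=\an\xi^{-1}.
\end{equation}
These are the two cases of \cite{dS}; the first condition is the form in which $\an\xi\varphi\in L^2$ is used there. In the second case the law of $a$ is denoted by $\nu_L$.

We use the following known facts on \eqref{BBM}, see \cite{BT,Rou,dS14}, and \cite[Section 1.1]{dS} for general $L$ and $\eps$. Almost surely there is a unique global solution $u\in C^1(\R,L^2(L\T))$ with $u(0)=a$. Its $H^1$ norm is conserved when it is finite. The measure $\nu_L$ is invariant under the flow.

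After removing the linear oscillation, the correlation is
\[
\cC_{\eps,L}(t,\xi)=e^{it\eps^{-2}\omega(\xi)}\,\E\big(\overline{\hat a(\xi)}\,\hat u(t\eps^{-2},\xi)\big),\qquad \xi\in\tfrac1L\Z^*.
\]
The frequency found in \cite{dS} is $\xi\Phi(\xi)$, where
\[
\Phi(\xi)=\frac2\pi\int_\R\frac{(1+k^2)\varphi(k)^2}{Q(\xi,k)Q(\xi,-k)}\,dk,\qquad Q(\xi,k)=3+\xi^2-\xi k+k^2 .
\]
For $\varphi=\an\cdot^{-1}$ this gives $\Phi(\xi)=2(3+\xi^2)^{-1}(12+3\xi^2)^{-1/2}$. We also set
\[
c(\xi)=1-\omega'(\xi)=\frac{\xi^2(3+\xi^2)}{(1+\xi^2)^2},
\]
and for $p>0$ we write $B_p$ for the $p$-periodic function equal to $t(1-t/p)$ on $[0,p]$.

\begin{theorem}\label{th:inv}
Let $\varphi=\an\cdot^{-1}$ and $R\ge1$. There exists $C$ such that for all $L\ge1$, $\eps\in(0,1]$, $t\in\R$ and $\xi\in\frac1L\Z^*$ with $R^{-1}\le|\xi|\le R$,
\[
\Big|\cC_{\eps,L}(t,\xi)-\frac1{1+\xi^2}\exp\Big(it\xi\Phi(\xi)-\frac{2B_p(t)}{3+\xi^2}\Big)\Big|\le C\Big((1+|t|)\,\eps^{1/8}+\frac{1+t^2}L\Big),
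\]
where $p=2\pi L\eps^2/c(\xi)$.
\end{theorem}

No relation between $\eps$ and $L$ is assumed. Since $B_p\le p/4$, and $B_p(t)\to|t|$ as $p\to\infty$, all the joint limits follow.

\begin{corollary}\label{cor:inv}
Let $\varphi=\an\cdot^{-1}$. Assume that $\eps_n\to0$, $L_n\to\infty$, $\eps_n^2L_n\to\ell\in[0,\infty]$ and $\frac1{L_n}\Z^*\ni\xi_n\to\xi\ne0$. Then for all $t\in\R$,
\[
\lim_{n\to\infty}\cC_{\eps_n,L_n}(t,\xi_n)=\frac{e^{it\xi\Phi(\xi)}}{1+\xi^2}\times
\begin{cases}
1&\text{if }\ell=0,\\
\exp\big(-\frac{2}{3+\xi^2}B_{2\pi\ell/c(\xi)}(t)\big)&\text{if }0<\ell<\infty,\\
\exp\big(-\frac{2}{3+\xi^2}|t|\big)&\text{if }\ell=\infty.
\end{cases}
\]
\end{corollary}

The second theorem covers all spectra and all frequencies.

\begin{theorem}\label{th:gen}
Let $\varphi$ be as above and $\eta\in(0,\frac14]$. There exists $C$ such that for all real $L\ge1$, all $0<\eps\le L^{-103}$, $|t|\le L^{1/2-\eta}$ and $\xi\in\frac1L\Z^*$,
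\[
\Big|\cC_{\eps,L}(t,\xi)-\varphi(\xi)^2e^{it\xi\Phi(\xi)}\Big(1+\frac{it\varphi(\xi)^2}{3\pi L\xi}\Big)^{-2}\Big|\le C\,\frac{1+t^2}L\Big(\varphi(\xi)^2+L^{-\eta}|\varphi(\xi)|\Big).
\]
\end{theorem}

\begin{corollary}
Let $L_n\to\infty$ be any sequence, $\eps_n\le L_n^{-103}$, and $\frac1{L_n}\Z^*\ni\xi_n\to\xi\in\R$ with $L_n|\xi_n|\to\infty$. Then $\cC_{\eps_n,L_n}(t,\xi_n)\to\varphi(\xi)^2e^{it\xi\Phi(\xi)}$ for all $t\in\R$.
\end{corollary}

\begin{remark}
Under its arithmetic condition, \cite[Theorem 1.1]{dS} has the error $e^{C(1+|t|)}L^{-1}\varphi(\xi)^2+f_{L,t}(\eps)|\varphi(\xi)|$, where $f_{L,t}$ tends to $0$ at an unspecified rate. It therefore reaches times of order $\ln L$. The growth $t^2/L$ obtained here is optimal, see Remark \ref{rm:sharp}.

The last factor of the main term in Theorem \ref{th:gen} does not appear in \cite{dS}. It comes from the interaction of the mode $\xi$ with itself, see \eqref{U}, and equals $1+O(|t|/L|\xi|)$. When $\varphi(0)\neq0$ it cannot be dropped for $|\xi|\sim1/L$, so the statement of \cite{dS} needs this correction at the lowest frequencies.
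\end{remark}

\begin{remark}
The damping has the following origin. A wave packet of frequency $\xi$ travels at speed $\omega'(\xi)$, while very long waves travel at speed $1$. As the packet crosses them, its phase is shifted by a multiple of their primitive, which is close to a Brownian bridge on $L\T$. The phase therefore diffuses, as in Kubo's model of line broadening \cite{Kubo}. After a relative displacement of one full turn, that is at $t=p$, the bridge returns to its starting point. For $\eps^{-2}\ll L\ll\eps^{-17/8}$, Theorem \ref{th:inv} thus shows that the correlation dies out and then recovers its full modulus.

The case $\ell=\infty$ of Corollary \ref{cor:inv} is a one-dimensional counterpart of \cite{LS}. It holds for all $t$, whereas \cite{LS} requires $|t|$ to be small.
\end{remark}

\begin{remark}
We expect Corollary \ref{cor:inv} to hold for general $\varphi$, with $\varphi(\xi)^2$ in front and $2\varphi(0)^2/(3+\xi^2)$ as the rate. We do not prove this: away from the invariant measure our results stop at $\eps\le L^{-103}$. What is missing is a bound on the higher moments of the solution that is uniform in $L$. The exponents $1/8$ and $103$ have not been optimised.
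\end{remark}

The proofs use no expansion in trees. For Theorem \ref{th:inv} we build an observable that almost rotates along the flow, and we estimate its defect in $L^2(\nu_L)$. By invariance, this static estimate holds at all times. This use of an invariant measure is due to Carati \cite{Car} and was applied to the Fermi-Pasta-Ulam chain in \cite{MBC}, see also \cite{BCM}. Most of the quadratic term is removed by a normal form, as in \cite{Sha,dS}. The normal form is singular at low frequencies, and we handle those by an exponential gauge. Such gauges were used for the Benjamin-Ono equation by Tao \cite{Tao}, and together with normal forms in \cite{IT}. Ours depends on the remaining time, and the key estimate is Proposition \ref{prop:phase}, which controls it uniformly in $L$. For Theorem \ref{th:gen}, the key point is that each mode takes part in only $L^{o(1)}$ non-trivial resonances, whatever $L$ is. Their first order contribution has mean zero.

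Section \ref{sec:NF} contains the normal form and Section \ref{sec:res} counts the resonances. The remainders are estimated in Section \ref{sec:rem}, and the theorems are deduced in Section \ref{sec:proof}.

\subsection{Notations}

\begin{notation}[Fourier coefficients]
We write $\Lambda=\frac1L\Z^*$, $\hat u(k)=(2\pi L)^{-1/2}\int_{L\T}u(x)e^{-ikx}dx$, $D=-i\partial_x$, $\rho(k)=\an k^{-2}=(1+k^2)^{-1}$ and
\[
\int F(k)\,d_Lk=\frac1{2\pi L}\sum_{k\in\Lambda}F(k).
\]
Solutions are real and have mean zero. Under $\nu_L$ we have $\E(\hat u(k)\hat u(k'))=\rho(k)\one_{k+k'=0}$.
\end{notation}

\begin{notation}[Fields]
The field of degree $j$ with symbol $K:\Lambda^j\to\mathbb C$ is
\[
K[u](x)=(2\pi L)^{-j/2}\sum_{k_1,\dots,k_j\in\Lambda}K(k_1,\dots,k_j)\prod_{i=1}^j\hat u(k_i)e^{ik_ix}.
\]
The letter $q$ stands for the total frequency $k_1+\dots+k_j$. For a finite sum $F$ of fields, $\|F\|_\infty$ is the sum of the suprema of the moduli of the symbols. In degree $3$ and at fixed $q$, we write $\iint H$ for $\iint H\rho(k_1)\rho(k_2)\rho(k_3)\,d_Lk_1d_Lk_2$, with $k_3=q-k_1-k_2\in\Lambda$.
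\end{notation}

\begin{notation}[Generator]
For a function $X$ of $u$, we write $\cL_0X$ and $\cL_1X$ for its derivatives in the directions $-Wu$ and $-W(u^2)$. With $\cL=\cL_0+\eps\cL_1$, we have $\frac d{ds}X(u(s))=(\cL X)(u(s))$.
\end{notation}

Implicit constants may depend on $\varphi$ and, in the proof of Theorem \ref{th:inv}, on $R$. They never depend on $\eps$, $L$, $t$ or $\xi$.

\section{Normal forms}\label{sec:NF}

\begin{definition}
For $q=k_1+k_2+k_3$ we set
\[
\Omega=\omega(q)-\omega(k_1)-\omega(k_2)-\omega(k_3),\qquad P=3+\tfrac12(q^2+k_1^2+k_2^2+k_3^2)+qk_1k_2k_3 .
\]
The triple $(k_1,k_2,k_3)$ is called trivial if one of the $k_j$ equals $q$.
\end{definition}

\begin{proposition}
If $q=k_1+k_2$, then
\begin{equation}\label{three}
\omega(q)-\omega(k_1)-\omega(k_2)=-\omega(q)\omega(k_1)\omega(k_2)Q(q,k_1).
\end{equation}
If $q=k_1+k_2+k_3$, then
\begin{equation}\label{four}
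\Omega=-\frac{(q-k_1)(q-k_2)(q-k_3)\,P}{\an q^2\an{k_1}^2\an{k_2}^2\an{k_3}^2},
\end{equation}
\begin{equation}\label{Plow}
P\ge3+\tfrac14(k_2^2+k_3^2)\quad\text{whenever } |qk_1|\le\tfrac12 .
\end{equation}
\end{proposition}

\begin{proof}
Identity \eqref{three}, which is in \cite{dS}, follows by clearing denominators. For \eqref{four}, let $\Pi(z)=z^4+e_2z^2-e_3z+e_4$ have the roots $k_1,k_2,k_3,-q$. As $\mathrm{Re}\,(i-x)^{-1}=-\omega(x)$, we have
\[
\Omega=\mathrm{Re}\frac{\Pi'(i)}{\Pi(i)}=\frac{e_3(3-e_2-e_4)}{|\Pi(i)|^2}.
\]
Here $e_3=-\prod_j(q-k_j)$ and $3-e_2-e_4=P$. Finally, \eqref{Plow} follows from $|k_2k_3|\le\frac12(k_2^2+k_3^2)$.
\end{proof}

\begin{definition}
Let $\kappa\in[0,1]$, and let $l=\one_{|D|\le\kappa}u$ be the long wave part of $u$. We set
\[
b(k_1,k_2)=-\frac{\one_{|k_1|>\kappa}\one_{|k_2|>\kappa}}{\omega(k_1)\omega(k_2)Q(k_1+k_2,k_1)},\qquad m(q,k)=\frac{\one_{|k|>\kappa}\one_{|q-k|>\kappa}}{\omega(k)Q(q,k)} .
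\]
We write $m[u]$ for the cubic field with symbol $m(q,k_1)$.
\end{definition}

The symbol $b$ is symmetric. Since $Q(k_1+k_2,k_1)\ge\an{k_1}\an{k_2}$ and $Q(q,k)\ge3+\frac12(q^2+k^2)$,
\begin{equation}\label{bm}
|b|\le\frac{\an{k_1}\an{k_2}}{|k_1k_2|},\qquad |m(q,k)|\le\frac2{|k|}.
\end{equation}
By Cauchy-Schwarz, for every $q$,
\begin{equation}\label{tri}
\frac1L\sum_{k_1+k_2+k_3=q}\frac{|\hat v_1(k_1)\hat v_2(k_2)\hat v_3(k_3)|}{|k_1|}\lesssim\prod_{j=1}^3\|v_j\|_{L^2},\qquad\|W(u^2)\|_{L^2}\lesssim\|u\|_{L^2}^2 .
\end{equation}
All the cubic symbols that we differentiate along the flow are bounded by a multiple of $\sum_j|k_j|^{-1}$. By \eqref{bm} and \eqref{tri}, the Fourier coefficients of the fields that we differentiate are continuous polynomials on $L^2$, so the chain rule applies.

\begin{proposition}\label{prop:NF}
For $q\in\Lambda$ with $|q|>2\kappa$,
\[
(\cL+i\omega(q))\big(\hat u(q)+\eps\,\widehat{b[u]}(q)\big)=-2i\eps\,\omega(q)\,\widehat{lu}(q)+2i\eps^2\,\widehat{m[u]}(q).
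\]
\end{proposition}

\begin{proof}
By \eqref{three}, the term of order $\eps$ has the symbol $-i\omega(q)(1-\one_{|k_1|>\kappa}\one_{|k_2|>\kappa})$. This equals $-i\omega(q)(\one_{|k_1|\le\kappa}+\one_{|k_2|\le\kappa})$, because $|q|>2\kappa$. The term of order $\eps^2$ is $\cL_1b[u]$, whose symbol is $-2i\omega(k_2+k_3)b(k_1,k_2+k_3)=2im(q,k_1)$.
\end{proof}

The singularity of $m$ at $k=0$ is odd. More precisely, if $|k|$ and $|q\pm k|$ exceed $\kappa$, then
\begin{equation}\label{sym}
m(q,k)+m(q,-k)=2f(q,k),\qquad f(q,k):=\frac{q(1+k^2)}{Q(q,k)Q(q,-k)} .
\end{equation}

\begin{lemma}\label{lem:riem}
Uniformly in $q\in\R$, we have $|f(q,k)|\lesssim1$, $\int|f(q,k)|\,d_Lk\lesssim1$ and
\[
\frac2{\pi L}\sum_{k\in\Lambda}f(q,k)\varphi(k)^2=q\Phi(q)+O(L^{-1}).
\]
\end{lemma}

\begin{proof}
The first two bounds follow from $|f|\lesssim|q|/(1+q^2+k^2)$. Being a bounded rational function of degree at most $4$, $f(q,\cdot)$ has uniformly bounded total variation. So does $f(q,\cdot)\varphi^2$, since $\varphi$ is bounded and Lipschitz and $\int_\R|f|\,dk\lesssim1$. This bounds the error in the Riemann sum.
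\end{proof}

\section{Resonances}\label{sec:res}

\subsection{Measure of the quasi-resonances}

We set $\min(1,\delta^2/\Omega^2)=1$ when $\Omega=0$.

\begin{proposition}\label{prop:meas}
Let $q\in\Lambda$ with $\frac1{4R}\le|q|\le2R$, and let $\delta\in(0,1]$.
\begin{itemize}
\item[(i)] We have $\iint\min(1,\delta^2/\Omega^2)\lesssim\delta^{1/4}+L^{-1}$.
\item[(ii)] If $k_1\in\Lambda$ and $|k_1|\le\frac1{8R}$, then $\Omega$ vanishes only on trivial triples, and
\[
\int\one_{\Omega\ne0}\min(1,\delta^2/\Omega^2)\,\rho(k_2)\,d_Lk_2\lesssim\delta .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) Fix $k_1$ and let $w=\rho(k_2)\rho(k_3)$. Then $\Omega/w$ is a polynomial in $k_2$ of degree at most $4$, and the coefficient of $k_2^4$ is
\[
A=\omega(q)-\omega(k_1)=\frac{(q-k_1)(1-qk_1)}{\an q^2\an{k_1}^2}.
\]
Let $\delta'>0$ and assume $A\ne0$. If $|\Omega|\le\delta'$ and $2^{-j-1}<w\le2^{-j}$, then $k_2$ lies within $(2^{j+1}\delta'/|A|)^{1/4}$ of one of the four complex roots. Summing over $j\ge0$,
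\[
\int\one_{|\Omega|\le\delta'}\,w\,d_Lk_2\lesssim(\delta'/|A|)^{1/4}+L^{-1}.
\]
Now $|A|^{-1/4}\lesssim1+|k_1-q|^{-1/2}+|k_1-1/q|^{-1/2}$. The integral of this function against $\rho(k_1)d_Lk_1$, over the $k_1$ at distance at least $1/L$ from $q$ and $1/q$, is bounded. The other $k_1$, at most four, contribute $O(L^{-1})$. Hence $\iint\one_{|\Omega|\le\delta'}\lesssim\delta'^{1/4}+L^{-1}$. We conclude with $\min(1,\delta^2/\Omega^2)\le4\sum_{j\ge0}4^{-j}\one_{|\Omega|\le2^j\delta}$.

(ii) Here $|qk_1|\le\frac14$ and $|q\pm k_1|\ge\frac1{8R}$. By \eqref{four} and \eqref{Plow},
\[
|\Omega|\gtrsim\frac{|q-k_2|}{\an{k_2}}\,\frac{|q-k_3|}{\an{k_3}}\gtrsim\min(1,|q-k_2|,|q-k_3|),
\]
where the last step uses $|q-k_2|+|q-k_3|\ge|q+k_1|$. The integral is thus at most a constant times $\delta^2+\frac1L\sum_{j\ge1}\min(1,\delta^2L^2/j^2)$, which is $O(\delta)$.
\end{proof}

\subsection{Counting the non-trivial resonances}

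Let $N=L^9$ and $\Lambda_N=\Lambda\cap[-N,N]$. For $q\in\Lambda_N$, let $\Gamma_q$ be the set of non-trivial triples in $\Lambda_N^3$ with sum $q$ and $|P|\le\frac1{32}L^{-24}$.

\begin{proposition}\label{prop:count}
For every $\gamma>0$ there exists $C_\gamma$ such that $\#\Gamma_q\le C_\gamma L^\gamma$ for all real $L\ge1$ and all $q\in\Lambda_N$. On $\Gamma_q$ we have $|m(q,k_1)|\lesssim1$. Every other non-trivial triple in $\Lambda_N^3$ with sum $q$ satisfies $|\Omega|\gtrsim L^{-99}$.
\end{proposition}

\begin{proof}
Write $q=n/L$ and $k_j=n_j/L$, so that $|n|,|n_j|\le L^{10}$. Then $L^4P=3L^4+L^2S+nn_1n_2n_3$, where
\[
S=\tfrac12(n^2+n_1^2+n_2^2+n_3^2)=n^2-nn_1+n_1^2-n_2n_3\in\Z\cap[0,2L^{20}].
\]
By Dirichlet's theorem there are integers $1\le A\le8L^{20}$ and $B\ge1$ with $|AL^2-B|<\frac18L^{-20}$. On $\Gamma_q$,
\[
|Ann_1n_2n_3+BS+3AL^4|\le AL^4|P|+|AL^2-B|S<\tfrac14+\tfrac14 .
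\]
So $Ann_1n_2n_3+BS=-M$, where $M\ge3$ is the integer nearest to $3AL^4$. This can be written
\begin{equation}\label{dioph}
d\,n_2n_3=B(n^2-nn_1+n_1^2)+M,\qquad d:=B-Ann_1 .
\end{equation}
The right-hand side is positive, so $d\ne0$. We multiply by $A^2n^2$ and use $Ann_1\equiv B$ modulo $d$. We find that $d$ divides
\[
B(A^2n^4-ABn^2+B^2)+MA^2n^2 .
\]
This integer is positive, independent of the triple, and bounded by a constant times a fixed power of $L$. By the divisor bound, $d$ takes $O_\gamma(L^\gamma)$ values. Each value determines $n_1$, hence $n_2+n_3$, and also $n_2n_3$ by \eqref{dioph}. It thus gives at most two triples.

On $\Gamma_q$ we have $|qk_1|>\frac12$ by \eqref{Plow}. If $|k_1|\le1$, this gives $|m(q,k_1)|\lesssim|q|/(1+q^2)$. If $|k_1|>1$, we use \eqref{bm}. The last claim follows from \eqref{four}, which gives $|\Omega|\gtrsim L^{-3}L^{-24}N^{-8}$.
\end{proof}

\section{Estimate on the remainder}\label{sec:rem}

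In Subsections \ref{sub:phase} and \ref{sub:inv} we take $\varphi=\an\cdot^{-1}$, we fix $\xi\in\Lambda$ with $R^{-1}\le|\xi|\le R$, and $\|\cdot\|$ is the norm of $L^2(\nu_L)$. We set $c=c(\xi)$ and
\[
\kappa=\eps^{3/4},\qquad\sigma=\eps^{1/8}+L^{-1/2},
\]
and we assume that $\eps$ is so small that $\kappa\le\frac1{100R}$. The parameter $r$ satisfies $|r|\le\eps^{-3}$. We refer to \cite{Jan} for Wick's formula and Wiener chaoses.

\subsection{The phase created by the long waves}\label{sub:phase}

\begin{definition}
We set
\[
\Theta_r(x)=-2\eps\,\omega(\xi)\int_0^rl(x-cs)\,ds,\qquad I_r[F]=\frac1{\sqrt{2\pi L}}\int_{L\T}e^{-i\xi x+i\Theta_r(x)}F(x)\,dx .
\]
\end{definition}

The field $\Theta_r$ is real, of degree $1$, with symbol
\[
\theta_r(k)=-2\eps\,\omega(\xi)\one_{|k|\le\kappa}\frac{1-e^{-ickr}}{ick}.
\]
Therefore
\begin{equation}\label{theta}
|\theta_r(k)|\lesssim\eps\min(|r|,|k|^{-1}),\qquad\int|\theta_r|\,d_Lk\lesssim\eps|\ln\eps| .
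\end{equation}
We have $-(\partial_r+c\partial_x)\Theta_r=2\eps\omega(\xi)l$. Since $\cL_0\Theta_r=-W\Theta_r$, this gives
\begin{equation}\label{transport}
(\cL-\partial_r+\omega'(\xi)\partial_x)\Theta_r=2\eps\omega(\xi)l+E_1+E_2,
\end{equation}
with $E_1=(\partial_x-W)\Theta_r$ and $E_2=\eps\cL_1\Theta_r$. The symbol of $E_1$ is $O(\eps\kappa^2)$. That of $E_2$ is $O(\eps^2)$, and it vanishes unless $0<|k_1+k_2|\le\kappa$. Writing primes for $x$-derivatives, integration by parts gives
\begin{equation}\label{ibp}
I_r[(D-\xi)F]=-I_r[\Theta_r'F],\qquad I_r[(D-\xi)^2F]=I_r[(\Theta_r'^2-i\Theta_r'')F].
\end{equation}

\begin{definition}
A sum $F$ of fields of degrees $1$ to $5$ is admissible if its symbols are bounded and vanish unless $\frac1{4R}\le|q|\le2R$. We set $\cN(F)=\sup_q\|\hat F(q)\|$.
\end{definition}

\begin{proposition}\label{prop:phase}
If $F$ is admissible, then $\|I_r[F]\|\lesssim\cN(F)+\eps|\ln\eps|\,\|F\|_\infty$.
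\end{proposition}

The proof uses the following lemma.

\begin{lemma}\label{lem:wick}
Let $K$ be a bounded symbol of degree $j\le5$ and $q\in\Lambda$. Then $\|\widehat{K[u]}(q)\|\lesssim\sup|K|$. Assume moreover that, at total frequency $q$, the symbol vanishes unless $k_i\in A$, for some index $i$ and some set $A$ of at most $2\kappa L$ points with $q\notin A$. Then $\|\widehat{K[u]}(q)\|\lesssim\kappa^{1/2}\sup|K|$.
\end{lemma}

\begin{proof}
We expand $\E|\widehat{K[u]}(q)|^2$ by Wick's formula. Each pairing has $j$ pairs, and each pair carries one frequency and one weight $\rho$. The prefactor is $(2\pi L)^{-(j-1)}$. Call a pair crossing if it joins the two factors. The frequencies of the crossing pairs add up to $q\ne0$, so there is at least one such pair. We eliminate its frequency with this constraint and bound its weight by $1$. What remains is at most $\sup|K|^2(\int\rho\,d_Lk)^{j-1}$.

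In the second case, the pair containing $k_i$ cannot be the only crossing pair, as this would force $k_i=q$. We eliminate another crossing pair, and the sum over $k_i\in A$ gives a factor $O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:phase}]
By truncation we may assume that the symbols have finite support. Let $Y_x=\Theta_r(x)-\Theta_r(0)$. By translation invariance,
\[
\|I_r[F]\|^2=\int_{L\T}e^{-i\xi x}\,\E\big(e^{iY_x}F(x)\overline{F(0)}\big)\,dx .
\]
For a polynomial $H$ in the real Gaussian field $u$, we have
\[
\E\big(e^{iY_x}H(u)\big)=v(x)\,\E H(u+i\mu_x),\qquad v(x)=\E e^{iY_x},\quad\mu_x=\E(Y_xu).
\]
Here $\hat\mu_x(k)=(2\pi L)^{-1/2}\theta_r(-k)\rho(k)(e^{-ikx}-1)$. The function $v$ is the covariance of the stationary field $e^{i\Theta_r}$, which has modulus one. Hence $v(x)=\sum_{k\in\frac1L\Z}v_ke^{ikx}$ with $v_k\ge0$ and $\sum v_k=1$.

We apply this with $H=F(x)\overline{F(0)}$ and expand by multilinearity. Consider the terms in which $j$ arguments of $F(x)$ and $j'$ arguments of $\overline{F(0)}$ are replaced by $i\mu_x$, and freeze the frequencies of these arguments. By \eqref{theta}, such terms are integrals, against measures independent of $x$ and of mass $O((\eps|\ln\eps|)^{j+j'})$, of quantities
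\[
J=\int_{L\T}e^{-i\xi'x}v(x)\,\E\big(G(x)\overline{G'(0)}\big)\,dx,\qquad\xi'\in\tfrac1L\Z .
\]
If $j=0$, then $G=F$. If $j\ge1$, then $G$ is obtained from a symbol of $F$ by freezing $j$ variables at values in $[-\kappa,\kappa]$. As $5\kappa<\frac1{4R}$, its symbol vanishes at total frequency $0$, and $G=0$ if all the variables are frozen. So $\cN(G)\lesssim\|F\|_\infty$ by Lemma \ref{lem:wick}. The same holds for $G'$. By translation invariance again,
\[
|J|=\Big|\sum_kv_k\,\E\big(\hat G(\xi'-k)\overline{\widehat{G'}(\xi'-k)}\big)\Big|\le\cN(G)\cN(G').
\]
Summing over $j$ and $j'$ gives $\|I_r[F]\|^2\lesssim(\cN(F)+\eps|\ln\eps|\|F\|_\infty)^2$.
\end{proof}

We record two consequences of Proposition \ref{prop:phase} and Lemma \ref{lem:wick}. For admissible $F$,
\begin{equation}\label{crude}
\|I_r[F]\|\lesssim\|F\|_\infty .
\end{equation}
Suppose in addition that each symbol of $F$ vanishes unless $|k_i|\le\kappa$, or unless $0<|q-k_i|\le\kappa$, for some fixed $i$. Then
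\begin{equation}\label{low}
\|I_r[F]\|\lesssim\kappa^{1/2}\|F\|_\infty .
\end{equation}

\subsection{The remainder for the invariant measure}\label{sub:inv}

\begin{definition}
Let $\chi$ be the indicator function of $\{|q-\xi|\le\frac1{2R}\}$, and set $Z_1=\chi(D)u$ and $Z_2=\chi(D)b[u]$. Let $K$ be the symmetric cubic symbol such that
\[
K[u]=2i\chi(D)m[u]+2i\omega(\xi)\,lZ_2 .
\]
We set $h=iK\one_{|\Omega|>\eps}/\Omega$, $Z_3=h[u]$, $\tilde\omega=\omega(\xi)-\eps^2\xi\Phi(\xi)$ and
\[
Z=Z_1+\eps Z_2+\eps^2Z_3,\qquad X_r=I_r[Z],\qquad\cR_r=(\cL-\partial_r+i\tilde\omega)X_r .
\]
\end{definition}

\begin{proposition}\label{prop:rem}
We have $\|\cR_r\|\lesssim\eps^2\sigma$ and $\|X_r-I_r[Z_1]\|\lesssim\eps^{1/4}$. If $L\le\eps^{-1/4}$, then $\cR=\cR_r$ does not depend on $r$ and $|\E(\overline{\hat u(\xi)}\cR)|\lesssim\eps^2/L$.
\end{proposition}

\begin{lemma}\label{lem:K}
We have $\|Z_2\|_\infty+\sup|K|\lesssim\kappa^{-1}$ and, uniformly in $q$,
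\begin{equation}\label{Kmeas}
\iint|K|^2\min(1,\eps^2/\Omega^2)\lesssim\sigma^2 .
\end{equation}
The function $\phi$ defined by $i\phi(q)=3\int K(k,-k,q)\rho(k)\,d_Lk$ satisfies
\begin{equation}\label{phi}
\phi(q)=\chi(q)\big(q\Phi(q)+O(\kappa+L^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $w(k)=|k|^{-1}\one_{\kappa<|k|\le1/(8R)}$. If $\chi(k_1+k_2)\ne0$, then $|k_1|$ or $|k_2|$ is at least $\frac1{4R}$. So \eqref{bm} gives $|\chi b|\lesssim1+w(k_1)+w(k_2)$ and $|K|\lesssim1+\sum_jw(k_j)$. This proves the first claim.

The term $lZ_2$ does not contribute to $K(k,-k,q)$. Indeed, its variable of size at most $\kappa$ would have to be $\pm k$, and then $b(\mp k,q)=0$. As $m(q,q)=0$,
\[
K(k,-k,q)=\tfrac{2i}3\chi(q)\big(m(q,k)+m(q,-k)\big).
\]
This is bounded: it is $0$ for $|k|\le\kappa$, we use \eqref{sym} for $\kappa<|k|\le\frac1{8R}$, and we use \eqref{bm} for larger $k$. Moreover \eqref{sym} applies to all but $O(1+\kappa L)$ values of $k$. With Lemma \ref{lem:riem}, this gives \eqref{phi}.

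If $\Omega=0$ and some $w(k_j)\ne0$, the triple is trivial by Proposition \ref{prop:meas}(ii), so $K$ is bounded there. Hence $|K|^2\lesssim1+\one_{\Omega\ne0}\sum_jw(k_j)^2$. By both parts of Proposition \ref{prop:meas}, the left-hand side of \eqref{Kmeas} is bounded by a constant times
\[
\eps^{1/4}+L^{-1}+\eps\int w^2\,d_Lk\lesssim\eps^{1/4}+L^{-1}+\eps/\kappa\lesssim\sigma^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rem}]
All the fields below have their frequencies within $\frac1{2R}+3\kappa$ of $\xi$, so they are admissible. By Lemma \ref{lem:K} we have $\sup|h|\lesssim(\eps\kappa)^{-1}$. Therefore
\begin{equation}\label{Zsup}
\|Z-Z_1\|_\infty\lesssim\eps/\kappa=\eps^{1/4},\qquad\|Z\|_\infty\lesssim1 ,
\end{equation}
and the bound on $X_r-I_r[Z_1]$ follows from \eqref{crude}.

Write $\omega(q)-\omega(\xi)=\omega'(\xi)(q-\xi)+(q-\xi)^2\lambda(q)$, with $\lambda$ bounded. By \eqref{ibp} and \eqref{transport},
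\[
\cR_r=I_r\Big[(\cL+i\omega(D))Z-i(D-\xi)^2\lambda(D)Z-i\eps^2\xi\Phi(\xi)Z+i(2\eps\omega(\xi)l+E_1+E_2)Z\Big].
\]
By Proposition \ref{prop:NF} and the definition of $h$,
\[
(\cL+i\omega(D))Z=-2i\eps\,\omega(D)\chi(D)(lu)+2i\eps^2\chi(D)m[u]-\eps^2(K\one_{|\Omega|>\eps})[u]+\eps^3\cL_1Z_3 .
\]
Using the definition of $K$, we get $\cR_r=\sum_{j=1}^6I_r[F_j]$ with
\begin{align*}
F_1&=\eps^2\big((K\one_{|\Omega|\le\eps})[u]-i\phi(D)u\big),&F_2&=\eps^3\big(\cL_1Z_3+2i\omega(\xi)lZ_3\big),\\
F_3&=i\eps^2\big(\phi(D)u-\xi\Phi(\xi)Z\big),&F_4&=2i\eps\big(\omega(\xi)lZ_1-\omega(D)\chi(D)(lu)\big),\\
F_5&=-i(D-\xi)^2\lambda(D)Z,&F_6&=i(E_1+E_2)Z .
\end{align*}
For $j=1,2$ we have $\eps|\ln\eps|\,\|F_j\|_\infty\lesssim\eps^{9/4}|\ln\eps|\lesssim\eps^2\sigma$. By Proposition \ref{prop:phase}, it is enough to bound $\cN(F_1)$ and $\cN(F_2)$.

\emph{The term $F_1$.} Since $\Omega=0$ on trivial triples, $i\phi(D)u$ is exactly the first chaos component of $(K\one_{|\Omega|\le\eps})[u]$. So $F_1$ belongs to the third chaos, and \eqref{Kmeas} gives
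\[
\|\hat F_1(q)\|^2=6\eps^4\iint|K|^2\one_{|\Omega|\le\eps}\lesssim\eps^4\sigma^2 .
\]

\emph{The term $F_2$.} By \eqref{Kmeas}, we have $\iint|h|^2\lesssim\eps^{-2}\sigma^2$ for all $q$. Both fields in $F_2$ have degree $4$ and non-zero total frequency, so they only have components in the chaoses of orders $4$ and $2$. We bound each component by the weighted $L^2$ norm of its unsymmetrised kernel. Contracting two variables of $h$ gives $0$, as $h$ vanishes on trivial triples.

The symbol of $\cL_1Z_3$ is $-3i\omega(k_1+k_2)h(k_1+k_2,k_3,k_4)$. Since $\int\rho(k_1)\rho(k-k_1)\,d_Lk_1\lesssim\rho(k)$, the component of order $4$ has squared norm $O(\iint|h|^2)$. Contracting $k_1$ with $k_2$ gives $0$, as $\omega(0)=0$. The other contractions give constant multiples of the kernel
\[
G(k_1,k_4)=\int\omega(k_1+k)\,h(k_1+k,-k,k_4)\,\rho(k)\,d_Lk .
\]
By Cauchy-Schwarz and $\omega^2\le\rho$, we have $\int|G(k_1,q-k_1)|^2\rho(q-k_1)\,d_Lk_1\lesssim\iint|h|^2$.

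The component of order $4$ of $lZ_3$ has squared norm $O(\sup_q\iint|h|^2)$. The component of order $2$ has the kernel $3\int_{|k|\le\kappa}h(k,k_2,k_3)\rho(k)\,d_Lk$. For fixed $|k|\le\kappa$ and fixed $k_2+k_3$, Proposition \ref{prop:meas}(ii) gives
\[
\int|h(k,k_2,k_3)|^2\rho(k_2)\,d_Lk_2\lesssim\kappa^{-2}\eps^{-1}.
\]
By Minkowski's inequality this component has norm $O(\eps^{-1/2})$. Altogether, $\cN(F_2)\lesssim\eps^2\sigma+\eps^{5/2}\lesssim\eps^2\sigma$.

\emph{The term $F_3$.} By \eqref{phi}, \eqref{Zsup} and the smoothness of $\Phi$,
\begin{equation}\label{F3}
F_3=\eps^2(D-\xi)G+\eps^2G',\qquad\|G\|_\infty\lesssim1,\quad\|G'\|_\infty\lesssim\eps^{1/4}+L^{-1}.
\end{equation}
The symbol of $\Theta_r'$ is $O(\eps)$. So \eqref{ibp} and \eqref{crude} give $\|I_r[F_3]\|\lesssim\eps^2(\eps^{1/4}+L^{-1})$.

\emph{The term $F_4$.} Its symbol is $2i\eps\one_{|k_1|\le\kappa}(\omega(\xi)\chi(k_2)-\omega(q)\chi(q))$. For $|q-\xi|\le\frac1{4R}$ both cut-offs equal $1$, so this symbol is $O(\eps|q-\xi|)$ everywhere. Hence $F_4=(D-\xi)G$ with $\|G\|_\infty\lesssim\eps$. By \eqref{ibp} and \eqref{low}, $\|I_r[F_4]\|\lesssim\eps^2\kappa^{1/2}$.

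\emph{The term $F_5$.} The symbol of $\Theta_r''$ is $O(\eps\kappa)$. By \eqref{ibp} and \eqref{low},
\[
\|I_r[F_5]\|\lesssim(\eps^2+\eps\kappa)\kappa^{1/2}\lesssim\eps^{2+1/8}.
\]

\emph{The term $F_6$.} We apply \eqref{crude} to $E_1Z$ and $E_2(Z-Z_1)$, and \eqref{low} to $E_2Z_1$. This gives
\[
\|I_r[F_6]\|\lesssim\eps\kappa^2+\eps^{9/4}+\eps^2\kappa^{1/2}\lesssim\eps^{9/4}.
\]

This proves that $\|\cR_r\|\lesssim\eps^2\sigma$. If $L\le\eps^{-1/4}$, then $\kappa<1/L$, so $l=0$ and $\Theta_r=0$. In that case $\cR_r=\hat F_1(\xi)+\hat F_2(\xi)+\hat F_3(\xi)$. The first two terms are orthogonal to the first chaos. The third has norm $O(\eps^2/L)$ by \eqref{F3}.
\end{proof}

\subsection{The remainder for general spectra}

We now take any $\varphi$ satisfying \eqref{hyp}, and $\kappa=0$. Let
\[
Y(t)=1+L^{-1/2}\|u(t\eps^{-2})\|_{H^{1/3}} .
\]
By the conservation of the $H^1$ norm in the first case of \eqref{hyp}, and by invariance in the second,
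\begin{equation}\label{Y}
\sup_{t\in\R}\E\,Y(t)^j\le C_j\qquad\text{for all }j\ge1 .
\end{equation}
For $y=(y_k)_{k\in\Lambda_N}$ with $y_{-k}=\bar y_k$, and for $q\in\Lambda_N$, we set
\begin{align}
U_q(y)&=\frac2{\pi L}\sum_{k\in\Lambda_N\setminus\{\pm q\}}f(q,k)|y_k|^2-\frac{|y_q|^2}{3\pi Lq},\label{U}\\
V_q(t,y)&=\frac1{\pi L}\sum_{\Gamma_q}m(q,k_1)e^{it\eps^{-2}\Omega}y_{k_1}y_{k_2}y_{k_3}.\notag
\end{align}
By Lemma \ref{lem:riem}, we can write $U_q(y)=\sum_kc_{qk}|y_k|^2$ with real coefficients and $\sum_k|c_{qk}|\lesssim1$.

\begin{proposition}\label{prop:eff}
Let $\eps\le L^{-103}$. There are $C^1$ functions $y_q(t)$, $q\in\Lambda_N$, with $y_{-q}=\bar y_q$, such that
\[
|y_q(t)-e^{it\eps^{-2}\omega(q)}\hat u(t\eps^{-2},q)|\lesssim L^{-100}Y(t)^3,
\]
\[
y_q'=iU_q(y)y_q+iV_q(t,y)+e_q,\qquad|e_q(t)|\lesssim L^{-3/2}Y(t)^9 .
\]
\end{proposition}

\begin{proof}
We split the triples with sum $q$ into four classes. The first consists of those with some $|k_j|>N$. The triples in $\Lambda_N^3$ are divided into the trivial ones, those of $\Gamma_q$, and the rest. Let $h$ now denote the symbol equal to $-2m(q,k_1)/\Omega$ on the last class and to $0$ elsewhere. We set
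\[
z_q=\hat u(q)+\eps\,\widehat{b[u]}(q)+\eps^2\,\widehat{h[u]}(q),\qquad y_q(t)=e^{it\eps^{-2}\omega(q)}z_q(t\eps^{-2}).
\]
The symbols $b$ and $h$ are real and even, so $z_{-q}=\bar z_q$. We have $\|u\|_{L^2}\le L^{1/2}Y$ and $|b|\lesssim L^2$. By Proposition \ref{prop:count}, $|h|\lesssim L^{99}/|k_1|$. Cauchy-Schwarz and \eqref{tri} give
\[
|\widehat{b[u]}(q)|\lesssim L^{5/2}Y^2,\qquad|\widehat{h[u]}(q)|\lesssim L^{201/2}Y^3,\qquad|\cL_1\widehat{h[u]}(q)|\lesssim L^{101}Y^4 .
\]
The first claim follows.

By Proposition \ref{prop:NF} and the choice of $h$, the quantity $\eps^{-2}(\cL+i\omega(q))z_q$ equals $\eps\cL_1\widehat{h[u]}(q)=O(L^{-2}Y^4)$ plus the sum of
\[
\frac i{\pi L}\,m(q,k_1)\,\hat u(k_1)\hat u(k_2)\hat u(k_3)
\]
over the first three classes. By \eqref{tri}, the first class contributes $O(L^{3/2}N^{-1/3}Y^3)=O(L^{-3/2}Y^3)$. The set $\Lambda_N$ has at most $2L^{10}$ points, so $\|z-\hat u\|_{\ell^2(\Lambda_N)}\lesssim L^{-95}Y^3$. By \eqref{tri} again, replacing $\hat u$ by $z$ in the next two classes costs $O(L^{-94}Y^9)$.

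The class $\Gamma_q$ gives $iV_q$. As $m(q,q)=0$, the trivial triples that contribute are $(k,q,-k)$ and $(k,-k,q)$ with $k\ne q$. These two triples coincide when $k=-q$. They therefore give
\[
\frac i{\pi L}\Big(2\sum_{k\ne\pm q}m(q,k)|z_k|^2+m(q,-q)|z_q|^2\Big)z_q .
\]
This is $iU_q(z)z_q$, by \eqref{sym} and $m(q,-q)=-\frac1{3q}$.
\end{proof}

\section{Proof of the results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:inv}]
By invariance, $|\cC_{\eps,L}|\le1$. We may thus assume that $\eps$ is small and $|t|\le\eps^{-1}$. Let $r=t\eps^{-2}$, and let $\|\cdot\|$ be the $L^2$ norm on the probability space. We have
\begin{equation}\label{duh}
\frac d{ds}\Big(e^{i\tilde\omega s}X_{r-s}(u(s))\Big)=e^{i\tilde\omega s}\,\cR_{r-s}(u(s)),
\end{equation}
and $I_0[Z_1]=\hat u(\xi)$. Since $u(s)$ has law $\nu_L$ for every $s$, Proposition \ref{prop:rem} gives
\begin{equation}\label{strong}
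\Big\|e^{i\tilde\omega r}\hat u(r,\xi)-I_r[Z_1](a)\Big\|\lesssim\eps^{1/4}+|t|\sigma .
\end{equation}

\emph{The case $L>\eps^{-1/4}$.} Here $\sigma\lesssim\eps^{1/8}$. The phase $\Theta_r$ only involves the modes $|k|\le\kappa$, so it is independent of $\hat u(\xi)$ and $Z_1$. Also $\E(\overline{\hat u(\xi)}Z_1(x))=(2\pi L)^{-1/2}\rho(\xi)e^{i\xi x}$. Therefore
\[
\E\big(\overline{\hat u(\xi)}\,I_r[Z_1]\big)=\rho(\xi)\,\E e^{i\Theta_r(0)}=\rho(\xi)\exp\Big(-\frac12\int|\theta_r|^2\rho\,d_Lk\Big).
\]
Parseval's identity for the indicator function of $[0,x]$ gives
\[
\int\frac{|1-e^{-ikx}|^2}{k^2}\,d_Lk=B_{2\pi L}(x),
\]
first for $0\le x\le2\pi L$, and then for all $x$ by periodicity. Inserting the factor $\one_{|k|\le\kappa}\rho(k)$ changes this integral by $O(\kappa^{-1})$. Since $B_{2\pi L}(cr)=c\eps^{-2}B_p(t)$ and $\omega(\xi)^2/c=(3+\xi^2)^{-1}$, we get
\[
\frac12\int|\theta_r|^2\rho\,d_Lk=\frac{2\eps^2\omega(\xi)^2}{c^2}B_{2\pi L}(cr)+O(\eps^2/\kappa)=\frac{2B_p(t)}{3+\xi^2}+O(\eps^{5/4}).
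\]
We pair \eqref{strong} with $\hat a(\xi)$ and use $\tilde\omega r=t\eps^{-2}\omega(\xi)-t\xi\Phi(\xi)$. This proves the estimate.

\emph{The case $L\le\eps^{-1/4}$.} Here $\Theta_r=0$, $\sigma\lesssim L^{-1/2}$ and $B_p(t)\lesssim\eps^2L\le L^{-1}$. Let $w(s)=e^{i\tilde\omega s}\hat u(s,\xi)$. By \eqref{strong}, $\|w(s)-w(0)\|\lesssim(1+|t|)L^{-1/2}$ for $|s|\le|r|$. We integrate \eqref{duh}, pair with $w(0)$, and use invariance:
\begin{multline*}
\E\big(\overline{w(0)}w(r)\big)-\rho(\xi)=O(\eps^{1/4})+r\,\E\big(\overline{\hat u(\xi)}\cR\big)\\
+\int_0^r\E\Big(\overline{(w(0)-w(s))}\,e^{i\tilde\omega s}\cR(u(s))\Big)\,ds .
\end{multline*}
By Proposition \ref{prop:rem} and Cauchy-Schwarz, the right-hand side is $O((1+t^2)/L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gen}]
We treat $t\ge0$; negative times are handled in the same way. Write $a_k=\hat a(k)$ and $T=1+t$. By \eqref{Y} and Cauchy-Schwarz, both $\cC_{\eps,L}(t,\xi)$ and $\varphi(\xi)^2$ are $O(L^{1/2}\an\xi^{-1/3}|\varphi(\xi)|)$. We may therefore assume that $L$ is large and that $\xi\in\Lambda_N$.

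Let $\gamma>0$ be small in terms of $\eta$. We write $A\preceq B$, or $A=O_*(B)$, when $|A|\le C_\gamma L^{C_0\gamma}B$ for an absolute constant $C_0$. Let $\mathcal G$ be the event on which
\[
\max_{k\in\Lambda_N}|a_k|\le L^\gamma,\qquad Y(0)\le L^\gamma,\qquad\int_0^tY(s)^9ds\le TL^\gamma .
\]
By \eqref{Y} and Markov's inequality, the probability of its complement is $O(L^{-j})$ for every $j$.

\emph{First order.} We work on $\mathcal G$, for $s\in[0,t]$, with $y$ as in Proposition \ref{prop:eff}. We have $y_q(0)-a_q\preceq L^{-100}$ and $\int_0^t|e_q|\preceq TL^{-3/2}$. As $U_q$ is real,
\[
\big||y_q(s)|-|y_q(0)|\big|\le\int_0^s\big(|V_q|+|e_q|\big).
\]
As long as $\max_k|y_k|\le2L^\gamma$, Proposition \ref{prop:count} gives $V_q\preceq L^{-1}$. Since $T\le2L^{1/2}$, a continuity argument shows that this bound on $y$ holds on all of $[0,t]$, and that $|y_q|^2-|a_q|^2\preceq T/L$. Set
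\[
y^0_q(s)=e^{isU_q(a)}a_q,\qquad\alpha_q(s)=\int_0^s\big(U_q(y(s'))-U_q(a)\big)ds' .
\]
Then $\alpha_q\preceq T^2/L$, and
\begin{equation}\label{vc}
y_q(s)=e^{isU_q(a)+i\alpha_q(s)}\Big(y_q(0)+\int_0^se^{-is'U_q(a)-i\alpha_q(s')}\big(iV_q(s',y)+e_q\big)ds'\Big).
\end{equation}
It follows that $y_q-y_q^0\preceq T^2/L$, and so $V_q(s,y)-V_q(s,y^0)\preceq T^2/L^2$.

\emph{Second order.} Let $\zeta=T^4L^{-2}+T^2L^{-3/2}$. We insert the last two bounds into $(|y_k|^2)'=2\,\mathrm{Re}\,\big(\bar y_k(iV_k+e_k)\big)$ and integrate twice. This gives $\alpha_\xi(t)=\alpha^1+O_*(\zeta)$, where
\[
\alpha^1=2\sum_kc_{\xi k}\int_0^t(t-s)\,\mathrm{Re}\big(i\,\overline{y_k^0(s)}\,V_k(s,y^0(s))\big)ds .
\]
Then \eqref{vc} yields $y_\xi(t)=y^0_\xi(t)+y^1+O_*(\zeta)$, where
\[
y^1=i\alpha^1y_\xi^0(t)+i\int_0^te^{i(t-s)U_\xi(a)}V_\xi(s,y^0(s))\,ds .
\]
The variable $\bar a_\xi y^1$ is a finite sum of monomials $\bar a_qa_{k_1}a_{k_2}a_{k_3}$, with $(k_1,k_2,k_3)\in\Gamma_q$, and of their conjugates. The coefficients depend only on the moduli $|a_k|$. The arguments of the $g_n$, $n\ge1$, are uniform, independent, and independent of the moduli. In a non-trivial triple the frequencies $-q,k_1,k_2,k_3$ do not cancel in pairs. Hence $\E(\bar a_\xi y^1)=0$.

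The $L^4$ norms of $y_\xi(t)$, $y^0_\xi(t)$ and $y^1$ are bounded by a constant times a fixed power of $L$. By H\"older's inequality, the complement of $\mathcal G$ thus contributes $O(L^{-2}|\varphi(\xi)|)$. Moreover $\zeta\lesssim T^2L^{-1-2\eta}$. Choosing $C_0\gamma\le\eta$, we obtain
\begin{equation}\label{red}
\cC_{\eps,L}(t,\xi)=\E\big(|a_\xi|^2e^{itU_\xi(a)}\big)+O\big(T^2L^{-1-\eta}|\varphi(\xi)|\big).
\end{equation}

\emph{The main term.} By \eqref{U}, $U_\xi(a)=U'-|a_\xi|^2/(3\pi L\xi)$, where $U'$ is independent of $a_\xi$. The variable $|a_\xi|^2$ is exponential with mean $\varphi(\xi)^2$, so
\[
\E\big(|a_\xi|^2e^{itU_\xi(a)}\big)=\varphi(\xi)^2\Big(1+\frac{it\varphi(\xi)^2}{3\pi L\xi}\Big)^{-2}\E e^{itU'} .
\]
By \eqref{hyp}, we have $\frac1L\sum_{|k|>N}\varphi(k)^2\lesssim N^{-2/3}$. Lemma \ref{lem:riem} then gives $\E U'=\xi\Phi(\xi)+O(L^{-1})$ and $\mathrm{Var}\,U'\lesssim L^{-1}$. Consequently $\E e^{itU'}=e^{it\xi\Phi(\xi)}+O(T^2/L)$, and the theorem follows from \eqref{red}.
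\end{proof}

\begin{remark}\label{rm:sharp}
Let $\xi$ tend to a non-zero limit at which $\varphi$ does not vanish. Then $\mathrm{Var}\,U'$ is of exact order $L^{-1}$, and
\[
\E e^{it(U'-\E U')}=1-\tfrac12t^2\,\mathrm{Var}\,U'+O(|t|^3L^{-3/2}).
\]
By \eqref{red}, the left-hand side in Theorem \ref{th:gen} is therefore of exact order $t^2/L$ for $1\ll|t|\le L^{1/2-\eta}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCM} D. Bambusi, A. Carati, A. Maiocchi, \emph{A survey on rigorous results for the dynamics of periodic FPU chains}, arXiv:2606.07018.

\bibitem{BT} J. L. Bona, N. Tzvetkov, \emph{Sharp well-posedness results for the BBM equation}, Discrete Contin. Dyn. Syst. 23 (2009).

\bibitem{Car} A. Carati, \emph{An averaging theorem for Hamiltonian dynamical systems in the thermodynamic limit}, J. Stat. Phys. 128 (2007).

\bibitem{DH1} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).

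\bibitem{DH2} Y. Deng, Z. Hani, \emph{Derivation of the wave kinetic equation: full range of scaling laws}, arXiv:2301.07063.

\bibitem{dS14} A.-S. de Suzzoni, \emph{Wave turbulence for the BBM equation: stability of a Gaussian statistics under the flow of BBM}, Comm. Math. Phys. 326 (2014).

\bibitem{dS} A.-S. de Suzzoni, \emph{Discrete wave turbulence for the Benjamin-Bona-Mahony equation, Part I: oscillations for the correlations between the solutions and its initial datum}, arXiv:2306.05249.

\bibitem{dSST} A.-S. de Suzzoni, A. Stingo, A. Touati, \emph{Wave turbulence for a semilinear Klein-Gordon system}, arXiv:2503.24222.

\bibitem{dST} A.-S. de Suzzoni, N. Tzvetkov, \emph{On the propagation of weakly nonlinear random dispersive waves}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{DKMV} A. Dymov, S. Kuksin, A. Maiocchi, S. Vladuts, \emph{The large-period limit for equations of discrete turbulence}, arXiv:2104.11967.

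\bibitem{FGH} E. Faou, P. Germain, Z. Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 29 (2016).

\bibitem{GLM} P. Germain, J. La, A. Menegaki, \emph{A review on the kinetic theory of oscillator chains}, arXiv:2606.01358.

\bibitem{IT} M. Ifrim, D. Tataru, \emph{Well-posedness and dispersive decay of small data solutions for the Benjamin-Ono equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{Kubo} R. Kubo, \emph{Note on the stochastic theory of resonance absorption}, J. Phys. Soc. Japan 9 (1954).

\bibitem{LS} J. Lukkarinen, H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).

\bibitem{MBC} A. Maiocchi, D. Bambusi, A. Carati, \emph{An averaging theorem for FPU in the thermodynamic limit}, J. Stat. Phys. 155 (2014).

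\bibitem{Naz} S. Nazarenko, \emph{Wave turbulence}, Lecture Notes in Physics 825, Springer, 2011.

\bibitem{Rou} D. Roum\'egoux, \emph{A symplectic non-squeezing theorem for BBM equation}, Dyn. Partial Differ. Equ. 7 (2010).

\bibitem{Sha} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Tao} T. Tao, \emph{Global well-posedness of the Benjamin-Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004).

\bibitem{VW} K. Vassilev, B. Wu, \emph{Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system}, arXiv:2605.19308.

\bibitem{Zah} S. Zahedi, \emph{Discrete wave turbulence for a coupled system of quintic Schr\"odinger equations}, arXiv:2603.02393.

\end{thebibliography}

\end{document}
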